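\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dd}{{\rm d}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\weak}{\rightharpoonup}
\newcommand{\loc}{{\rm loc}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\step}[1]{\medskip\noindent{\bf #1.}}

\begin{document}

\title{Nonstationary Weak Limits of Smooth Harmonic Maps\\ and the Realization of Defect Measures}
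\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a weak $W^{1,2}$ limit of smooth harmonic maps into a closed Riemannian manifold need not be stationary, in any domain dimension $m\ge 3$. The conjecture of Li and Tian on the stationarity of weak limits, known to fail for singular stationary maps, thus fails for smooth maps as well. The proof rests on a realization theorem (Theorem~\ref{thm:realization}), which produces a target metric and an entire harmonic map from a divergence-free stress tensor. It yields a converse to the blow-up formula for cones in $\R^3$ (Theorem~\ref{thm:cone}): a positive energy density on the sphere and a finite family of weighted rays arise together as the blow-down of an entire smooth harmonic map if and only if their total force vanishes. In particular, the defect measure can be carried by a single half-line. As a further application, we obtain examples on flat tori, with a line segment as the concentration set in dimension three (Theorem~\ref{thm:closed}).
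\end{abstract}

\section{Introduction}

The subject of this paper is the behaviour of harmonic maps under weak convergence. A smooth harmonic map $u:(M^m,g)\to(N,h)$ satisfies two systems of equations. Variations in the target give the harmonic map system. Variations in the domain give the conservation law
\begin{equation}\label{eq:conservation}
\dv\big(u^*h-\tfrac12|\dd u|^2g\big)=0 .
\end{equation}
For maps of class $W^{1,2}$ the second system does not follow from the first, and a weak solution of both is called \emph{stationary}. We ask whether \eqref{eq:conservation} passes to the weak limit along sequences of smooth harmonic maps with bounded energy.

The distinction between the two notions of solution is basic to the regularity theory. Stationary maps are smooth off a closed $\HH^{m-2}$-null set, by Evans \cite{evans} and Bethuel \cite{bethuel}. Weakly harmonic maps can be discontinuous everywhere, by Rivi\`ere \cite{riviere}. For energy minimizers the question does not arise, since their convergence is strong (Schoen--Uhlenbeck \cite{su}, Luckhaus \cite{luckhaus}).

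For general stationary maps, Lin \cite{lin} proved that the energy lost in a weak limit is a measure $\nu$ carried by an $(m-2)$-rectifiable set. Its density is a sum of energies of harmonic spheres; see Lin--Rivi\`ere \cite{lr} and Naber--Valtorta \cite{nv}. The tensor in \eqref{eq:conservation} is quadratic in $\dd u$ but is not a combination of minors, so the compensated compactness theory of Murat \cite{murat} and Tartar \cite{tartar} does not make it weakly continuous. What survives is the blow-up formula of Li--Tian \cite{lt}, by which the first variations of the limit map and of $\nu$ cancel. Li and Tian conjectured \cite[\S5]{lt} that the limit map is stationary by itself.

Ding--Li--Li \cite{dll} disproved this conjecture with a sequence of stationary maps in dimension three. More recently, Li--Wang \cite{lw} found a stationary map on a domain in $\R^5$ with a nonstationary tangent map, and Han--Li--Wen \cite{hlw} obtained a related example for singular Yang--Mills connections. In all these examples the members of the sequence are already singular. To our knowledge, the case of \emph{smooth} harmonic maps, which is the one that governs the compactness of classical solutions, has remained open.

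Smoothness is a real constraint here. A $0$-homogeneous map with a harmonic link is an exact solution away from its vertex, so a singular example can be found among harmonic maps of $\Sp^2$. A smooth example must solve a three-dimensional problem near the point where a line of bubbles ends. In that region the tension of the line has to be transferred to the surrounding map.

We reverse the usual order of the unknowns. Equation \eqref{eq:conservation} is linear and underdetermined in the tensor $P=u^*h$, and we first solve it for a positive definite $P$ with the required asymptotics. For an embedding $u$, equation \eqref{eq:conservation} is the tangential part of the harmonic map system. The normal part can then be removed by a conformal change of $h$ that is trivial on the image. The main point is to keep $h$ smooth on a \emph{compact} manifold. The image of $u$ accumulates on the limit sphere and on the bubbles, and it is not a submanifold where these meet. We arrange that no correction is needed near those points. The idea of designing the target metric to force a given asymptotic behaviour goes back at least to White's example of nonunique tangent maps \cite{white}.

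Our results are as follows.
\begin{enumerate}
\item[(i)] Every closed manifold of dimension at least five carries a smooth metric for which, on the Euclidean ball of each dimension $m\ge3$, some sequence of smooth harmonic maps has a nonstationary weak limit (Corollary~\ref{cor:main}).
\item[(ii)] For cones in $\R^3$ with positive smooth density and finitely many rays, the blow-up formula is the only restriction on the pair formed by the limiting energy density and the defect measure (Theorem~\ref{thm:cone}).
\item[(iii)] Nonstationary limits also occur on closed domains, including all flat three-tori (Theorem~\ref{thm:closed}).
\end{enumerate}
We stress that the target metrics are constructed for the purpose and are only of class $C^\infty$. We make no claim about real-analytic targets, round spheres, or targets of dimension less than five.

The paper proceeds as follows. In \S\ref{sec:prelim} we fix notation and recall the blow-up formula. In \S\ref{sec:stress} we construct the stress tensors, and in \S\ref{sec:realization} we realize them by harmonic maps. The weak limits are computed in \S\ref{sec:limits}, and closed domains are treated in \S\ref{sec:closed}. Appendix~A contains the proof of a standard lemma on the symmetric divergence equation.

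\section{The Stress--Energy Tensor and Weak Limits of Harmonic Maps}\label{sec:prelim}

This section collects the identities used later. Vectors and covectors on the domain are identified through the domain metric.

\subsection{Harmonic Maps and the Stress--Energy Tensor}

For a symmetric $2$-tensor $P$ on $(M,g)$, put
\[
S(P):=P-\tfrac12(\tr P)\,g .
\]
In dimension three the linear map $S$ is invertible, with $S^{-1}(T)=T-(\tr T)g$.

Let $u:(M,g)\to(N,h)$ be smooth, with tension field $\tau(u)=\tr\nabla\dd u$. Then $|\dd u|^2=\tr u^*h$, and $S(u^*h)$ is the stress--energy tensor of Baird--Eells \cite{be}. It satisfies
\begin{equation}\label{eq:tangential}
\dv S(u^*h)=h(\tau(u),\dd u).
\end{equation}
For a smooth family of maps $u_\e$, the product rule gives
\begin{equation}\label{eq:family}
h(\tau(u_\e),\p_\e u_\e)=\dv\big(h(\dd u_\e,\p_\e u_\e)\big)-\tfrac12\p_\e|\dd u_\e|^2 .
\end{equation}
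Finally, let $\Phi\in C^\infty(N)$ satisfy $\Phi\circ u=0$. The conformal transformation law of the Levi--Civita connection shows that the tension field of $u$ for the metric $e^{2\Phi}h$ is
\begin{equation}\label{eq:conformal}
\tau(u)-|\dd u|^2\,(\grad_h\Phi)\circ u .
\end{equation}

We shall need to prescribe $\grad\Phi$ along a graph.

\begin{lemma}\label{lem:normal}
Let $B$ be a manifold, possibly with boundary, let $F\subset\R^D$ be a submanifold, and let $h$ be a metric on $B\times F$. Let $\Gamma$ be the graph of a smooth map $A:B\to F$, and let $\xi$ be a smooth vector field along $\Gamma$ that is normal to $\Gamma$. Then there is $\Phi\in C^\infty(B\times F)$ with $\Phi=0$ and $\grad_h\Phi=\xi$ on $\Gamma$. Moreover, $\Phi(y,\cdot)\equiv0$ for every $y$ at which $\xi$ vanishes.
\end{lemma}

\begin{proof}
Let $b(y)\in T_{A(y)}F\subset\R^D$ represent, in the Euclidean inner product, the restriction of $h(\xi,\cdot)$ to $T_{A(y)}F$. Set $\Phi(y,w):=b(y)\cdot(w-A(y))$. Along $\Gamma$, the covectors $\dd\Phi$ and $h(\xi,\cdot)$ both vanish on $T\Gamma$ and agree on $TF$. Hence they are equal.
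\end{proof}

\subsection{Defect Measures and the Blow-up Formula}

A weakly harmonic map $u\in W^{1,2}_\loc(M;N)$ is \emph{stationary} if $\dv S(u^*h)=0$ in the sense of distributions. Smooth harmonic maps are stationary by \eqref{eq:tangential}.

Let $N$ be closed, and let $u_j$ be stationary maps with $u_j\weak u$ in $W^{1,2}_\loc$ and
\[
|\dd u_j|^2\,\dd V\weak|\dd u|^2\,\dd V+\nu
\]
as Radon measures. We call $\nu$ the \emph{defect measure}. By Lin \cite{lin} and Li--Tian \cite{lt}, $\nu$ is a weighted $(m-2)$-dimensional Hausdorff measure on a rectifiable set $\Sigma$, and
\begin{equation}\label{eq:blowup}
2\int\langle S(u^*h),\nabla Y\rangle\,\dd V=\int\dv_\Sigma Y\,\dd\nu
\end{equation}
for every smooth compactly supported vector field $Y$. We use \eqref{eq:blowup} only for the necessity part of Theorem~\ref{thm:cone}.

On $\R^3$ we write $r=|x|$ and $\omega=x/r$. The symbol $g_\Sp$ denotes both the round metric of $\Sp^2$ and its pull-back $r^{-2}(g-\dd r^2)$ under $\omega$. For $\mu\in C^\infty(\Sp^2)$,
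\begin{equation}\label{eq:hedgehog}
S(\mu g_\Sp)=-\mu\,r^{-2}\,\dd r^2,\qquad
\dv S(\mu g_\Sp)=-\Big(\int_{\Sp^2}\mu\,\omega\,\dd\omega\Big)\delta_0 ,
\end{equation}
where the second identity follows by integrating along rays. This vector is the one in the balancing condition of Brezis--Coron--Lieb \cite{bcl}.

Fix distinct directions $\omega_1,\dots,\omega_k\in\Sp^2$, where $k\ge0$, and let $L_i:=\{s\omega_i:s\ge0\}$. For each $i$ choose orthonormal linear coordinates $(\zeta_i,z_i)\in\C\times\R$ with $z_i=\omega_i\cdot x$. For any function $\sigma$,
\begin{equation}\label{eq:string}
S(\sigma|\dd\zeta_i|^2)=-\sigma\,\dd z_i^2,\qquad\text{and}\qquad
\dv\big(\dd z_i^2\,\HH^1\llcorner L_i\big)=\omega_i\,\delta_0 .
\end{equation}
Consequently, if $u^*h=\mu g_\Sp$ and $\nu=\sum_i\theta_i\HH^1\llcorner L_i$, then \eqref{eq:blowup} is equivalent to the \emph{balancing condition}
\begin{equation}\label{eq:balance}
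2\int_{\Sp^2}\mu\,\omega\,\dd\omega+\sum_{i=1}^k\theta_i\,\omega_i=0 .
\end{equation}

\subsection{The Radial Compactification}

Let $X:=\R^3\sqcup\Sp^2$ be the compactification of $\R^3$ in which $(t,\omega)$, with $t=1/r$, are smooth coordinates near $\p X=\{t=0\}$. It is diffeomorphic to a closed ball. In these coordinates the Euclidean cometric and Laplacian are
\begin{equation}\label{eq:collar}
g^{-1}=t^2\big(t^2\,\p_t\otimes\p_t+g_\Sp^{-1}\big),\qquad
\Delta=t^2\big(t^2\p_t^2+\Delta_{\Sp^2}\big).
\end{equation}
Put $p_i:=(0,\omega_i)\in\p X$ and $X^*:=X\setminus\{p_1,\dots,p_k\}$. We record three facts.
\begin{enumerate}
\item[(F1)] Let $T$ be a symmetric tensor on $\R^3\setminus\{0\}$ whose Cartesian components are smooth and homogeneous of degree $-4$. Then $T$ extends smoothly to $\p X$, and its pull-back to $\p X$ is zero. Indeed, $\dd x=t^{-1}\dd\omega-t^{-2}\omega\,\dd t$, so $t^2\dd x$ is smooth and pulls back to zero on $\p X$.
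\item[(F2)] Identify $\Sp^2$ with $\C\cup\{\infty\}$. The map $\zeta_i=\zeta_i(\omega)/t$ extends to a smooth map from $X\setminus\{(0,\pm\omega_i)\}$ to $\Sp^2$, with the constant value $\infty$ on the boundary.
\item[(F3)] If $\sigma\ge0$ is smooth on $\C$ and equals $c|\zeta|^{-4}$ for $|\zeta|\ge1$, then $\gamma=\sigma|\dd\zeta|^2$ is a smooth tensor on $\Sp^2$. It is a Riemannian metric when $\sigma>0$. In that case $\zeta_i:\R^3\to(\Sp^2,\gamma)$ is harmonic, because $\Delta\zeta_i=0$ and $\nabla\zeta_i\cdot\nabla\zeta_i=0$.
\end{enumerate}

\section{Divergence-Free Stress Tensors with Prescribed Asymptotics}\label{sec:stress}

In this section we solve the linear equation $\dv S(P)=0$ on $\R^3$, with no reference to a map. Fix functions $\chi_i\in C^\infty(X;[0,1])$ with disjoint supports, such that $\chi_i=1$ near $p_i$ and $\chi_i=0$ near $(0,-\omega_i)$.

\begin{definition}\label{def:type}
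Let $\mu\in C^\infty(\Sp^2)$ and $\theta=(\theta_1,\dots,\theta_k)\in[0,\infty)^k$. A symmetric tensor $P$ on $\R^3$ has \emph{type} $(\mu,\theta)$ if
\begin{equation}\label{eq:type}
P=H+\sum_{i=1}^k\chi_i\,\zeta_i^*\gamma_i ,
\end{equation}
where
\begin{enumerate}
\item[(i)] $H$ is smooth on $X$, and its pull-back to $\p X$ is $\mu g_\Sp$;
\item[(ii)] $\gamma_i=\sigma_i|\dd\zeta|^2$ is as in (F3), with $2\int_\C\sigma_i=\theta_i$.
\end{enumerate}
We call $H$ the \emph{regular part} of $P$. The tensor $P$ is \emph{admissible} if $\dv S(P)=0$ on $\R^3$, $P$ is positive definite on $X^*$, $H$ is positive definite near each $p_i$, and $\sigma_i>0$ for each $i$.
\end{definition}

By (F2), a tensor of type $(\mu,\theta)$ is smooth on $X^*$ and pulls back to $\mu g_\Sp$ on $\p X\cap X^*$. Types add when tensors are added.

\begin{theorem}\label{thm:stress}
If $\mu>0$ and $\theta_1,\dots,\theta_k>0$ satisfy \eqref{eq:balance}, then there is an admissible tensor of type $(\mu,\theta)$.
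\end{theorem}

The proof uses the following known lemma; see Isett--Oh \cite{io} for a quantitative version. A proof is included in Appendix~A.

\begin{lemma}\label{lem:div}
Let $\Omega\subset\R^3$ be open and connected, and let $K\subset\Omega$ be compact. There is a compact set $K'\subset\Omega$ with the following property. If $e$ is a smooth vector field supported in $K$ and $\int e\cdot Z\,\dd x=0$ for every Euclidean Killing field $Z$, then $e=\dv T$ for a smooth symmetric tensor $T$ supported in $K'$. The tensor $T$ can be chosen to depend linearly and continuously on $e$ in the $C^\infty$ topology.
\end{lemma}

\noindent{\bf Proof of Theorem \ref{thm:stress}.}
There are four steps. The first three treat a density with a large constant part, and the last removes this restriction.

\step{1} \emph{A radial solution.}
Choose a smooth nondecreasing function $a$ on $[0,\infty)$ that equals $r^4$ near $0$ and is constant for $r\ge1$. Set
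\[
b(r):=\int_0^r\frac{a'(s)}{2s^2}\,\dd s,\qquad P_0:=\frac{a(r)}{r^4}\,\dd r^2+b(r)\,g_\Sp .
\]
Near the origin $b=r^2$, so $P_0$ is the Euclidean metric there. For $r\ge1$ we have $P_0=a(1)\,\dd t^2+b(1)g_\Sp$. Thus $P_0$ is a smooth Riemannian metric on $X$.

The radial and tangential eigenvalues of $S(P_0)$ are
\[
S_r=\frac{a}{2r^4}-\frac{b}{r^2},\qquad S_\perp=-\frac{a}{2r^4}.
\]
Therefore
\[
r^2\dv S(P_0)=\big((r^2S_r)'-2rS_\perp\big)\,\dd r=\Big(\frac{a'}{2r^2}-b'\Big)\dd r=0 .
\]
After dividing by $b(1)$, we may assume that $P_0$ has type $(1,0)$.

\step{2} \emph{A single ray in an exterior domain.}
Fix a positive radial function $\sigma_*$ as in (F3), with $2\int_\C\sigma_*=1$. Let $\kappa_i$ be a smooth function of $z_i/r$ with values in $[0,1]$, equal to $1$ near $z_i/r=1$ and to $0$ for $z_i/r\le\frac12$. By \eqref{eq:string},
\[
T_i:=S\big(\kappa_i\,\sigma_*(\zeta_i)|\dd\zeta_i|^2\big)=-\kappa_i\,\sigma_*(\zeta_i)\,\dd z_i^2,
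\qquad \dv T_i=-\sigma_*(\zeta_i)\,\p_{z_i}\kappa_i\;\omega_i .
\]
Choose $R_0$ so large that $|\zeta_i|\ge1$ on the support of $\dd\kappa_i$ in $\{r\ge R_0\}$. In this exterior domain $\dv T_i$ is homogeneous of degree $-5$. Write it as $r^{-5}(e_0\,\omega+e')$, where $e_0$ is a smooth function and $e'$ is a smooth tangent field on $\Sp^2$.

For any function $f$ and tangent field $W$ on $\Sp^2$, a direct computation gives
\begin{equation}\label{eq:homog}
\dv\Big(r^{-4}\big(f\,\omega\otimes\omega+\omega\otimes W+W\otimes\omega\big)\Big)
=r^{-5}\big((\dv_{\Sp^2}W-2f)\,\omega-W\big).
\end{equation}
Let $T_i'$ be the tensor on the left with $W=e'$ and $f=\frac12(\dv_{\Sp^2}e'+e_0)$. Then $T_i+T_i'$ is divergence-free for $r\ge R_0$. It is invariant under the group $O(2)$ of orthogonal maps that fix $\omega_i$.

For a symmetric tensor $T$ that is divergence-free on $\{r\ge R_0\}$ and a Killing field $Z$, the flux
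\[
\mathcal F(T,Z):=\int_{\p B_R}T(Z,\omega)\,\dd\HH^2
\]
does not depend on $R\ge R_0$. On the rotations about the origin, $\mathcal F(T_i+T_i',\cdot)$ is an $O(2)$-invariant linear form on $\mathfrak{so}(3)$, and so it vanishes. For a constant field $Z$, the contribution of $T_i'$ is $O(R^{-2})$. Projecting the upper half of $\p B_R$ to the $\zeta_i$-plane and letting $R\to\infty$, we find
\begin{equation}\label{eq:flux}
\mathcal F(T_i+T_i',Z)=-(\omega_i\cdot Z)\int_\C\sigma_*=-\tfrac12\,\omega_i\cdot Z .
\end{equation}

\step{3} \emph{Filling in the ball.}
Set
\[
v:=-\frac{3}{8\pi}\sum_i\theta_i\omega_i,\qquad
T:=S\big((v\cdot\omega)g_\Sp\big)+\sum_i\theta_i(T_i+T_i')\quad\text{on }\{r\ge R_0\}.
\]
By \eqref{eq:hedgehog}, the first term is divergence-free in this domain. Its flux vanishes on rotations and equals $-\frac{4\pi}{3}v\cdot Z$ on constant fields. With \eqref{eq:flux}, this gives $\mathcal F(T,Z)=0$ for every Killing field $Z$.

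Let $\eta$ be a smooth function that vanishes near $\overline{B_{R_0}}$ and equals $1$ outside $B_{2R_0}$. The field $\dv(\eta T)$ has compact support, and $\int\dv(\eta T)\cdot Z\,\dd x=\mathcal F(T,Z)=0$. Lemma~\ref{lem:div} gives a compactly supported $T''$ with $\dv(\eta T+T'')=0$ on $\R^3$.

By (F1) and (F2), the tensor $P_1:=S^{-1}(\eta T+T'')$ has type $(v\cdot\omega,\theta)$, with $\sigma_i=\theta_i\sigma_*$. Since $X$ is compact, the regular part of $\Lambda P_0+P_1$ is positive definite on all of $X$ once the constant $\Lambda$ is large. We fix such a $\Lambda$. Then $\Lambda P_0+P_1$ is admissible, of type $(\Lambda+v\cdot\omega,\theta)$.

\step{4} \emph{General densities.}
Choose $\delta\in(0,1)$ so small that $\mu':=\mu-\delta(\Lambda+v\cdot\omega)\ge0$. Both $(\mu,\theta)$ and $(\Lambda+v\cdot\omega,\theta)$ satisfy \eqref{eq:balance}, and hence so does $(\mu',(1-\delta)\theta)$. Consider the nonnegative tensor-valued measure
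\[
\mathsf P:=\mu'g_\Sp\,\dd x+\frac{1-\delta}{2}\sum_i\theta_i\,|\dd\zeta_i|^2\,\HH^1\llcorner L_i .
\]
By \eqref{eq:hedgehog} and \eqref{eq:string}, $\dv S(\mathsf P)=0$ on $\R^3$ in the sense of distributions. Let $\rho\ge0$ be a radial mollifier supported in $B_1$. Then $P_2:=\mathsf P*\rho$ is smooth and nonnegative, and $\dv S(P_2)=0$.

We claim that $P_2$ has type $(\mu',(1-\delta)\theta)$. For $r\ge2$, the first term of $\mathsf P$ contributes
\[
H_2:=\int\rho(y)\,\pi_y^*(\mu'g_\Sp)\,\dd y,\qquad
\pi_y(x):=\frac{x-y}{|x-y|}=\frac{\omega-ty}{|\omega-ty|}.
\]
The maps $\pi_y$ are smooth in $(t,\omega,y)$ up to $t=0$, where they reduce to $\omega$. So $H_2$ is smooth and nonnegative on $X$, and it pulls back to $\mu'g_\Sp$ on $\p X$. The $i$-th ray contributes a tensor supported within distance $1$ of $L_i$. For $z_i\ge1$ it equals
\[
\tfrac12(1-\delta)\theta_i\,\bar\rho(\zeta_i)|\dd\zeta_i|^2,\qquad \bar\rho(\zeta):=\int_\R\rho(\zeta,z)\,\dd z .
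\]
It differs from $\chi_i$ times this expression by a tensor with compact support in $\R^3$. The claim follows, and the regular part of $P_2$ equals $H_2$ near each $p_i$.

Now $P:=\delta(\Lambda P_0+P_1)+P_2$ has type $(\mu,\theta)$. Adding $P_2$ preserves each of the positivity conditions in Definition~\ref{def:type}, so $P$ is admissible. \qed

\section{Realization Theorem: From Stress Tensors to Harmonic Maps}\label{sec:realization}

We now show that the conservation law is the only compatibility condition for $P$ to be induced by a harmonic map. We write $\iota:\R^3\to X$ for the inclusion, and regard $\Sp^2$ also as the unit sphere in $\R^3$.

\subsection{Statement of the Theorem}

\begin{theorem}\label{thm:realization}
Let $P$ be an admissible tensor, written as in \eqref{eq:type}. There are a smooth map $A:X^*\to\Sp^2$ and a smooth Riemannian metric $h$ on the compact manifold $X\times\Sp^2$ such that:
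\begin{enumerate}
\item[\rm(i)] the map $u:=(\iota,A):\R^3\to(X\times\Sp^2,h)$ is harmonic;
\item[\rm(ii)] the pull-back of $h$ under $({\rm id},A):X^*\to X\times\Sp^2$ is $P$;
\item[\rm(iii)] each $p_i$ has a neighbourhood $U_i\subset X$ such that $A=\zeta_i$ on $U_i\setminus\{p_i\}$, and $h$ is the product metric $H+\gamma_i$ on $U_i\times\Sp^2$.
\end{enumerate}
\end{theorem}

\begin{remark}
The closure of the graph of $A$ contains the whole fibre $\{p_i\}\times\Sp^2$. This fibre is the bubble that forms along $L_i$. Property (iii) is what keeps $h$ smooth where the fibre meets the rest of the graph.
\end{remark}

\subsection{Proof of Theorem \ref{thm:realization}}

\step{1} \emph{The map.}
Choose disjoint coordinate half-balls $D_i\subset X$ centred at $p_i$, on which $\chi_i=1$ and $H$ is positive definite. The punctured half-ball $D_i\setminus\{p_i\}$ is contractible, so $\zeta_i$ is smoothly homotopic there to the constant $\infty$. Inserting a cutoff function as the homotopy parameter, we obtain a smooth map $A:X^*\to\Sp^2$. It equals $\zeta_i$ on $D_i'\setminus\{p_i\}$ for a smaller half-ball $D_i'$, and it equals $\infty$ outside $\bigcup_iD_i$. Let $\Gamma\subset X^*\times\Sp^2$ be its graph.

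\step{2} \emph{A metric that induces $P$.}
Let $w$ be the $\R^3$-valued coordinate on $\Sp^2$. The tensor
\[
h':=P+|\dd w-\dd A|^2
\]
is a Riemannian metric on $X^*\times\Sp^2$, and it induces $P$ on $\Gamma$. Over $D_i'\setminus\{p_i\}$ the product metric $H+\gamma_i$ also induces $P$ on $\Gamma$, by \eqref{eq:type}. Take $\phi_i\in C_c^\infty(D_i';[0,1])$ with $\phi_i=1$ on a neighbourhood $U_i$ of $p_i$, and set
\[
h_1:=\sum_i\phi_i\,(H+\gamma_i)+\Big(1-\sum_i\phi_i\Big)h' .
\]
This is a smooth metric on all of $X\times\Sp^2$, and it satisfies (ii) and (iii).

\step{3} \emph{The tension field.}
Let $\tau$ be the tension field of $u$ for $h_1$. Since $\dv S(P)=0$, identity \eqref{eq:tangential} shows that $\tau$ is normal to $\Gamma$.

Over $U_i\cap\R^3$ the target metric is a product, and the second component $\zeta_i$ of $u$ is harmonic by (F3). So $\tau$ is tangent to the factor $X$ there. Such a vector is normal to $\Gamma$ only if it is zero, because $\Gamma$ is a graph over $X^*$. Hence $\tau=0$ on $U_i\cap\R^3$.

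Next consider a point of $\p X\cap X^*$. In local coordinates on $X\times\Sp^2$, the components $u^a$ are smooth functions of $(t,\omega)$ up to $t=0$. By \eqref{eq:collar},
\[
\tau^a=\Delta u^a+\Gamma^a_{bc}(u)\,g^{-1}(\dd u^b,\dd u^c)
\]
is $t^2$ times a smooth function, where $\Gamma^a_{bc}$ are the Christoffel symbols of $h_1$. Also
\[
|\dd u|^2=t^2\big(t^2P(\p_t,\p_t)+\tr_{g_\Sp}P\big)
\]
is $t^2$ times a smooth \emph{positive} function. It follows that $\xi:=\tau/|\dd u|^2$ extends to a smooth normal field along all of $\Gamma$. It vanishes over $U_i\setminus\{p_i\}$.

\step{4} \emph{The conformal correction.}
Apply Lemma~\ref{lem:normal} with $B=X^*$ and $F=\Sp^2$. The resulting function $\Phi$ vanishes on $(U_i\setminus\{p_i\})\times\Sp^2$, so it extends smoothly by zero to $X\times\Sp^2$. Put $h:=e^{2\Phi}h_1$. Properties (ii) and (iii) persist, and $u$ is harmonic by \eqref{eq:conformal}. \qed

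\section{Nonstationary Weak Limits}\label{sec:limits}

We combine the two preceding theorems and compute the blow-down of the resulting map.

\begin{theorem}\label{thm:cone}
Let $N$ be a closed manifold of dimension at least five. Let $\mu\in C^\infty(\Sp^2)$ be positive, let $\omega_1,\dots,\omega_k\in\Sp^2$ be distinct, and let $\theta_1,\dots,\theta_k>0$. The following are equivalent.
\begin{enumerate}
\item[\rm(i)] The balancing condition \eqref{eq:balance} holds.
\item[\rm(ii)] There are a smooth metric $h$ on $N$, a smooth harmonic map $u:\R^3\to(N,h)$, and a harmonic embedding $\varphi:\Sp^2\to(N,h)$ with $\varphi^*h=\mu g_\Sp$, such that the maps $u_\lambda(x):=u(\lambda x)$ satisfy, as $\lambda\to\infty$,
\begin{gather}
u_\lambda\weak u_\infty:=\varphi(x/|x|)\qquad\text{in }W^{1,2}_\loc(\R^3),\label{eq:weaklimit}\\
|\dd u_\lambda|^2\,\dd x\weak|\dd u_\infty|^2\,\dd x+\sum_{i=1}^k\theta_i\,\HH^1\llcorner L_i .\label{eq:defect}
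\end{gather}
\end{enumerate}
In this case $u_\infty$ is weakly harmonic, and
\begin{equation}\label{eq:force}
\dv S(u_\infty^*h)=\frac12\Big(\sum_{i=1}^k\theta_i\omega_i\Big)\delta_0 .
\end{equation}
\end{theorem}

\noindent{\bf Proof.}
That (ii) implies (i) is the blow-up formula \eqref{eq:blowup}. We prove the converse in three steps. Take $P$ from Theorem~\ref{thm:stress}, and take $A$, $h$, $u$ from Theorem~\ref{thm:realization}.

\step{1} \emph{The closed target.}
The manifold $X\times\Sp^2$ embeds in $\R^5$ as a closed tubular neighbourhood of a two-sphere. Extend $h$ smoothly to an open neighbourhood of it, and take the product with the Euclidean space $\R^{d-5}$, where $d=\dim N$. Place this open set in a chart of $N$. By a partition of unity, there is a metric on $N$ that agrees with the product metric near $X\times\Sp^2\times\{0\}$. We still call it $h$. The map $u$ is harmonic into $(N,h)$.

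\step{2} \emph{The limit map.}
For $\omega\notin\{\omega_1,\dots,\omega_k\}$ define $\varphi(\omega):=\big((0,\omega),A(0,\omega)\big)$. By (F2), $A(0,\omega)=\infty$ for $\omega\neq\omega_i$ near $\omega_i$. Hence $\varphi$ extends to a smooth embedding of $\Sp^2$. By Theorem~\ref{thm:realization}(ii) and continuity, $\varphi^*h=\mu g_\Sp$.

In the coordinates $(t,\omega)$, the dilation by $\lambda$ is $(t,\omega)\mapsto(t/\lambda,\omega)$. Since $A$ is smooth on $X^*$, we have $u_\lambda\to u_\infty$ in $C^\infty_\loc$ away from the origin and the rays. So $u_\infty$ is harmonic there, and by continuity it is harmonic on $\R^3\setminus\{0\}$. Equivalently, $\varphi$ is harmonic. As $|\dd u_\infty|=O(1/r)$, a cutoff at the origin shows that $u_\infty$ is weakly harmonic on $\R^3$.

\step{3} \emph{The energy.}
By \eqref{eq:type},
\[
|\dd u_\lambda|^2(x)=\lambda^2(\tr H)(\lambda x)+\sum_i2\lambda^2\sigma_i(\lambda\zeta_i)\,\chi_i(\lambda x).
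\]
By \eqref{eq:collar}, $|\tr H|\le Cr^{-2}$ on $\R^3$, and $r^2\tr H\to2\mu(\omega)$ as $r\to\infty$. By dominated convergence, the first term tends to $2\mu r^{-2}=|\dd u_\infty|^2$ in $L^1_\loc$.

Test the $i$-th summand against $f\in C_c(\R^3)$, and substitute $\zeta=\lambda\zeta_i$. This gives
\[
\int_\R\int_\C2\sigma_i(\zeta)\,\chi_i(\zeta,\lambda z)\,f(\zeta/\lambda,z)\,\dd\zeta\,\dd z
\longrightarrow\theta_i\int_0^\infty f(0,z)\,\dd z ,
\]
because $\chi_i(\zeta,\lambda z)$ tends to $1$ for $z>0$ and to $0$ for $z<0$. This proves \eqref{eq:defect}. In particular the energies are locally bounded, so \eqref{eq:weaklimit} follows from Step~2. Finally, \eqref{eq:force} follows from \eqref{eq:hedgehog} and \eqref{eq:balance}. \qed

\begin{corollary}\label{cor:main}
Every closed manifold $N$ of dimension at least five has a smooth metric $h$ with the following property. For each $m\ge3$ there are smooth harmonic maps $u_j:B^m\to(N,h)$ on the Euclidean unit ball, with uniformly bounded energy, whose weak limit is not stationary. Their defect measure is $\HH^{m-2}$ restricted to an $(m-2)$-dimensional half-ball, and so it is not a stationary varifold.
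\end{corollary}

\begin{proof}
Take $k=1$, $\theta_1=1$, $\omega_1=e_3$, and $\mu=1-\frac{3}{8\pi}\,\omega\cdot e_3$. Then $\mu>0$ and \eqref{eq:balance} holds. For $m=3$, use the maps $u_j(x)=u(jx)$ of Theorem~\ref{thm:cone}; the right-hand side of \eqref{eq:force} is $\frac12e_3\delta_0\ne0$.

For $m>3$, extend these maps to $\R^3\times\R^{m-3}$ so that they are constant in the last variables. The defect measure becomes $\HH^{m-2}\llcorner(L_1\times\R^{m-3})$. The divergence of the stress--energy tensor of the limit becomes $\frac12e_3\,\HH^{m-3}\llcorner(\{0\}\times\R^{m-3})$.
\end{proof}

\section{A Further Application: Closed Domains}\label{sec:closed}

The examples above come from dilations, which a closed domain does not have. We now join two copies of the entire solution along a segment and transplant the result. The target metric must then serve a whole family of maps at once. This imposes one more compatibility condition, which comes from \eqref{eq:family}.

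\begin{theorem}\label{thm:closed}
Let $(M,g)$ be a closed connected Riemannian three-manifold that contains an open set isometric to a Euclidean ball. Let $I$ be a closed segment in this ball, with endpoints $q_-\neq q_+$ and unit direction $e_3$ from $q_-$ to $q_+$. There are a smooth metric $\tilde h$ on $M\times\T^{10}$ and smooth harmonic embeddings $V_\e:M\to(M\times\T^{10},\tilde h)$, $0<\e<\e_0$, such that, as $\e\to0$:
\begin{enumerate}
\item[\rm(i)] $V_\e\weak V_0$ in $W^{1,2}(M)$, with defect measure $\HH^1\llcorner I$;
\item[\rm(ii)] $V_0$ is weakly harmonic and is smooth on $M\setminus\{q_-,q_+\}$;
\item[\rm(iii)] $\dv S(V_0^*\tilde h)=\frac12e_3\,(\delta_{q_-}-\delta_{q_+})$.
\end{enumerate}
In particular, $V_0$ is not stationary.
\end{theorem}

Taking products of the domain with a flat torus, we obtain nonstationary limits on flat tori of every dimension $m\ge3$.

\medskip
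\noindent{\bf Proof of Theorem \ref{thm:closed}.}
The proof has five steps.

\step{1} \emph{The model.}
Let $u=(\iota,A)$ and $h$ be given by Theorem~\ref{thm:realization} for the data of Corollary~\ref{cor:main}. Write $p=p_1$, $\zeta=\zeta_1$, $z=z_1$ and $\gamma=\gamma_1$. Identify $X$ with the closed unit ball of $\R^3$.

Extend $h$ across $\p X\times\Sp^2$, keeping its product form near $\{p\}\times\Sp^2$. Take the product with the radial direction of $\Sp^2\subset\R^3$, and patch with Euclidean metrics. We obtain a metric $h$ on $\R^3\times\R^3$, metrics $H$ and $\gamma$ on $\R^3$, and open sets $U\ni p$ and $O\supset\Sp^2$ in $\R^3$, such that:
\begin{enumerate}
\item[(a)] $u$ is harmonic into $(\R^3\times\R^3,h)$;
\item[(b)] $h=H+\gamma$ on $U\times O$;
\item[(c)] on $\iota^{-1}(U)$ we have $A=\zeta$, and $\iota$ is harmonic into $(\R^3,H)$.
\end{enumerate}

\step{2} \emph{A solution near $I$.}
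Use coordinates $(\zeta,z)$ on the flat ball with $q_\pm=(0,\pm\ell)$. Set $x^-:=(\zeta,\ell+z)$ and $x^+:=(\zeta,\ell-z)$, and define
\[
y_\e^\pm:=\iota(x^\pm/\e),\qquad w_\e^\pm:=A(x^\pm/\e).
\]
Let $W$ be a thin tubular neighbourhood of $I$, and put $W_-:=W\cap\{z<\ell/2\}$ and $W_+:=W\cap\{z>-\ell/2\}$. If $W$ is thin enough and $\e_0$ is small enough, then
\[
y^+_\e(W_-)\subset U,\qquad y^-_\e(W_+)\subset U\qquad\text{for }0<\e\le\e_0 .
\]
By (c), $w_\e^+=w_\e^-=\zeta/\e$ on $W_-\cap W_+$. So these two maps define a single map $w_\e$ on $W$, equal to $w_\e^\pm$ on $W_\pm$. Put
\[
v_\e:=(y^-_\e,y^+_\e,w_\e):W\to\R^9 .
\]
In the boundary coordinates of $X$ we have $y^\pm_\e=(\e/|x^\pm|,\,x^\pm/|x^\pm|)$. Hence $v_\e(x)$ extends smoothly to $(W\setminus I)\times[0,\e_0]$.

Define two metrics on $\R^9$, with coordinates $(y^-,y^+,w)$, by
\[
h^\pm:=h(y^\pm,w)+H(y^\mp).
\]
By (a) and (c), $v_\e$ is harmonic on $W_\pm$ for $h^\pm$. By (b), $h^+=h^-$ on $U\times U\times O$, and this set contains $v_\e(W_-\cap W_+)$.

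Choose $\chi\in C^\infty(M;[0,1])$ with $\chi=1$ on $W\cap\{z\le-\ell/4\}$ and $\chi=0$ on $W\cap\{z\ge\ell/4\}$. Put $h_x:=\chi(x)h^-+(1-\chi(x))h^+$. Near each point $(x,v_\e(x))$ with $x\in W$, the metric $h_x$ does not depend on $x$, and $v_\e$ is harmonic for it.

\step{3} \emph{The compatibility conditions.}
Take $\phi\in C_c^\infty(W)$ with $\phi=1$ near $I$, and extend $\bar v_\e:=\phi\,v_\e$ by zero to $M$. The set $K:=\operatorname{supp}\phi\setminus\operatorname{int}\{\phi=1\}$ is a compact subset of the connected open set $W\setminus I$. Define
\[
Q_\e:=h_x(\dd\bar v_\e,\dd\bar v_\e),\qquad \beta_\e:=h_x(\dd\bar v_\e,\p_\e\bar v_\e).
\]
Outside $K$, the map $\bar v_\e$ is locally either zero or harmonic for a fixed metric. By \eqref{eq:tangential} and \eqref{eq:family}, the two expressions
\[
\dv S(Q_\e),\qquad \dv\beta_\e-\tfrac12\p_\e\tr Q_\e
\]
are supported in $K$. They therefore extend smoothly to $M\times[0,\e_0]$.

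For $\e>0$, the first expression is the divergence of a smooth symmetric tensor with compact support in $W$. So it is orthogonal to the Euclidean Killing fields, and by continuity the same holds at $\e=0$. Lemma~\ref{lem:div} gives tensors $Q'_\e$, smooth on $M\times[0,\e_0]$ and supported in a fixed compact subset of $W\setminus I$, such that
\begin{equation}\label{eq:first}
\dv S(Q_\e+Q'_\e)=0 .
\end{equation}

Put $f_\e:=\dv\beta_\e-\frac12\p_\e\tr(Q_\e+Q_\e')$, which is smooth on $M\times[0,\e_0]$. Let $\lambda$ be a function on $[0,\e_0]$ such that $\frac32\lambda'(\e)$ is the mean value of $f_\e$ over $M$. Solving the Poisson equation on $M$, we find one-forms $\alpha_\e$, smooth on $M\times[0,\e_0]$, with
\begin{equation}\label{eq:second}
\dv\alpha_\e=\tfrac32\lambda'(\e)-f_\e .
\end{equation}
If we choose first $\lambda(0)$ and then a constant $\Lambda$ large enough, the tensor
\[
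G:=\lambda(s)\,g+Q'_s+\alpha_s\otimes\dd s+\dd s\otimes\alpha_s+\Lambda\,\dd s^2
\]
is a Riemannian metric on $M\times[0,\e_0]$.

\step{4} \emph{The target metric.}
Equip $M\times[0,\e_0]\times\R^9$ with the metric $\hat h:=G+h_x$, and set $V_\e(x):=(x,\e,\bar v_\e(x))$. Then
\[
V_\e^*\hat h=\lambda(\e)g+Q'_\e+Q_\e,\qquad
\hat h(\dd V_\e,\p_\e V_\e)=\alpha_\e+\beta_\e .
\]
Let $\tau$ be the tension field of $V_\e$. By \eqref{eq:tangential} and \eqref{eq:first}, $\tau$ is orthogonal to $\dd V_\e(TM)$. By \eqref{eq:family} and \eqref{eq:second}, it is orthogonal to $\p_\e V_\e$. So $\tau$ is normal to the graph of $(x,\e)\mapsto\bar v_\e(x)$.

Outside $K$, the $\R^9$-component of $\tau$ vanishes. Where $\phi=1$ locally, this follows from Step~2. Where $\phi=0$ locally, it holds because the slice $M\times[0,\e_0]\times\{0\}$ is totally geodesic for $\hat h$. A normal vector to the graph with zero $\R^9$-component is zero. Hence $\xi:=\tau/|\dd V_\e|^2$ is supported over $K\times[0,\e_0]$, and it is smooth up to $\e=0$.

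Apply Lemma~\ref{lem:normal} with $B=(M\setminus I)\times[0,\e_0]$ and $F=\R^9$, and extend $\Phi$ by zero across $I$. By \eqref{eq:conformal}, every $V_\e$ is harmonic for $\tilde h:=e^{2\Phi}\hat h$, and $V_\e^*\tilde h=V_\e^*\hat h$. All the maps take values in $M\times[0,\e_0]\times D$ for a fixed closed ball $D\subset\R^9$. Embed this set in $M\times\T^{10}$ and extend $\tilde h$ smoothly.

\step{5} \emph{The limit.}
Away from $I$, the maps $V_\e$ converge smoothly. Near $I\cap W_\pm$,
\[
V_\e^*\tilde h=\lambda(\e)\,g+(y_\e^\mp)^*H+\big(u(x^\pm/\e)\big)^*h .
\]
The first two terms converge smoothly there and have divergence-free stress. The last term is described by Theorem~\ref{thm:cone} and its proof, with the ray $L_1$ running along $I$ from $q_\pm$. Assertions (i)--(iii) now follow from \eqref{eq:weaklimit}--\eqref{eq:force}. \qed

\appendix
\section{Proof of Lemma \ref{lem:div}}

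We start from the scalar case. For each compact $K\subset\Omega$ there are a compact $K_1\subset\Omega$ and a continuous linear operator $\mathcal B$ with the following property: if $f$ is smooth, supported in $K$, and has integral zero, then $\mathcal Bf$ is a smooth vector field supported in $K_1$ with $\dv\mathcal Bf=f$. On a cube this is the compactly supported Poincar\'e lemma, proved by iterated integration. The general case follows by a partition of unity, after moving the integral of each piece to one fixed cube along a chain of overlapping cubes; see also Bogovski\u{\i} \cite{bogovskii}.

We then symmetrize, following Belinfante \cite{belinfante}. Repeated indices are summed. Since $e$ is orthogonal to the translations, we may set $E^{ij}:=(\mathcal Be^i)^j$, so that $\p_jE^{ij}=e^i$. Since $e$ is orthogonal to the rotations,
\[
\int(E^{ij}-E^{ji})\,\dd x=\int(x^ie^j-x^je^i)\,\dd x=0 .
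\]
Apply the scalar case again, now for the set $K_1$. This gives compactly supported functions $C^{ijk}=-C^{jik}$ with $2\p_kC^{ijk}=E^{ij}-E^{ji}$. Put
\[
D^{ijk}:=C^{ijk}-C^{ikj}-C^{jki},\qquad T^{ij}:=E^{ij}-\p_kD^{ijk}.
\]
We have $D^{ijk}=-D^{ikj}$, so $\p_jT^{ij}=e^i$. We also have $D^{ijk}-D^{jik}=2C^{ijk}$, so $T^{ij}=T^{ji}$. Each operation is linear and continuous, and the supports lie in a compact subset of $\Omega$ that depends only on $K$. \qed

\end{document}
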